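\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{ithm}[2]{\par\medskip\noindent\textbf{Theorem \ref{#1}} (#2)\textbf{.}\ \itshape}{\par\medskip}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dd}{\mathrm d}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1}. #2\par\noindent}

\title{Topological stability and finiteness for spacetimes with timelike Ricci curvature bounded below}
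\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a lower bound on the timelike Ricci curvature, such as the strong energy condition, controls the topology of globally hyperbolic spacetimes with compact Cauchy hypersurfaces. There are three main results.
\begin{itemize}
\item If four-dimensional spacetimes with a uniform such bound converge, in the measured Lorentzian Gromov--Hausdorff sense, to a smooth four-dimensional spacetime, then they are eventually diffeomorphic to it. The fundamental group is stable in every dimension.
\item Stability of the topology fails in every spacetime dimension at least five, even under the strong energy condition and with a flat limit.
\item Non-collapsed spacetimes of bounded size have only finitely many fundamental groups and, if four-dimensional and orientable, only finitely many diffeomorphism types.
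\end{itemize}
The first and the third are Lorentzian counterparts of theorems of Cheeger--Colding and of Anderson. They require no bound on sectional curvature, on an injectivity radius, or on the geometry of a Cauchy hypersurface. Both follow from a sharp Bishop-type inequality which counts timelike geodesics in phase space.
\end{abstract}

\tableofcontents

\section{Introduction}
One of the main uses of Gromov--Hausdorff convergence in Riemannian geometry is to control topology by curvature. For Ricci curvature there are two basic results of this kind. Anderson's \emph{finiteness theorem} \cite{And90} says that closed $n$-manifolds with Ricci curvature and volume bounded below and diameter bounded above have finitely many fundamental groups. In dimension three, Zhu \cite{Zhu93} obtained finitely many homotopy types. The \emph{stability theorem} of Cheeger and Colding \cite[Thm.\ A.1.12]{CC97}, which follows work of Perelman \cite{Per94} and Colding \cite{Col97}, says that closed $n$-manifolds with a uniform lower Ricci bound which converge to a closed smooth $n$-manifold are eventually diffeomorphic to it.
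\smallskip

For a spacetime $(M,g)$, the corresponding assumption is
\begin{equation}\label{RK}\tag{$\mathrm{R}_K$}
\Ric(v,v)\geq -K|v|^2\quad\text{for all timelike }v,\qquad |v|^2:=-g(v,v),
\end{equation}
where $K\geq0$. For $K=0$ this is the strong energy condition of general relativity. Lorentzian notions of Gromov--Hausdorff convergence were developed by Noldus \cite{Nol04}, M\"uller \cite{Mue22}, Minguzzi--Suhr \cite{MS24} and Mondino--S\"amann \cite{MS25}; for measured versions see \cite[Sec.\ 9]{MS25} and \cite{BS25}. Mondino and S\"amann proved pre-compactness under a timelike sectional curvature bound together with bounds along a Cauchy hypersurface, and proposed timelike Ricci curvature as the next step. Later work includes compactness theorems for generalized cones \cite{Ket26,CGS26}, stability of timelike Ricci bounds under uniform limits of metrics \cite{MRS26}, and almost splitting under timelike sectional curvature bounds \cite{GGM26}.
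\smallskip

Much less is known about topology. M\"uller's finiteness theorem \cite{Mue22} assumes, among other things, bounds on the timelike sectional curvature and on a timelike injectivity radius. In the setting of \cite[Thm.\ 8.9]{MS25} a Cauchy hypersurface inherits a lower Ricci bound, so Riemannian theorems apply to it. Under \eqref{RK} this reduction is not available, because the Gauss equation involves sectional curvatures. Moreover, the unit timelike vectors at a point form a set of infinite volume, so Bishop's inequality and the notion of almost maximal volume have no direct analogue. To our knowledge, neither finiteness nor stability was known under \eqref{RK}. We prove both, and we find that stability, unlike in positive signature, depends on the dimension.

\subsection*{Main results and outline of the paper}
Section \ref{sec-conv} fixes the setting. A \emph{Cauchy slab} is the compact region between two Cauchy hypersurfaces. Slabs $A_i$ \emph{converge} to a slab $A$ if there are maps $A_i\to A$, not assumed continuous, under which the time-separations converge uniformly and the volume measures converge weakly. Our main result, proved in Sections \ref{sec-loc} and \ref{sec-stab}, is the following.

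\begin{ithm}{thm-stab}{Topological stability}
Let $M_i$ and $M$ be globally hyperbolic spacetimes of dimension $n+1$ with compact Cauchy hypersurfaces. Assume that all $M_i$ satisfy \eqref{RK}, and that Cauchy slabs $A_i\subset M_i$ converge to a Cauchy slab $A\subset M$. Then, for all large $i$:
\begin{enumerate}
\item $\pi_1(M_i)\cong\pi_1(M)$;
\item if $n+1\leq4$, the Cauchy hypersurfaces of $M_i$ are diffeomorphic to those of $M$, and so $M_i$ is diffeomorphic to $M$.
\end{enumerate}
\end{ithm}

In Section \ref{sec-ex} we show that the restriction on the dimension is sharp.

\begin{ithm}{thm-ex}{Failure in higher dimensions}
For every $n\geq4$ there are globally hyperbolic spacetimes $M_i$ of dimension $n+1$, with compact Cauchy hypersurfaces and satisfying the strong energy condition, which contain Cauchy slabs converging to the slab $[0,1]\times\T^n$ of the flat spacetime $\R\times\T^n$, while $b_2(M_i)\to\infty$.
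\end{ithm}

Section \ref{sec-fin} contains the finiteness theorem. Its hypotheses are phrased through nested sets, in the spirit of the covered spaces of \cite{MS25}. For a version in terms of mean curvature, which contains Anderson's theorem, see Corollary \ref{cor-fin}.

\begin{ithm}{thm-fin}{Finiteness}
Fix $n\geq1$, $K\geq0$ and $T,V_0,v_0>0$. Consider the globally hyperbolic spacetimes of dimension $n+1$ which satisfy \eqref{RK} and admit a compact Cauchy hypersurface $U_0$ and open causally convex sets $U_2\supset U_1\supset U_0$ with
\begin{enumerate}
\item \textbf{Bounded size:} $\diam^\tau(U_2)\leq T$ and $\vol(U_2)\leq V_0$;
\item \textbf{Non-collapsing:} $\vol(I^\pm(x)\cap U_{j+1})\geq v_0$ for $x\in U_j$ and $j=0,1$.
\end{enumerate}
These spacetimes have finitely many fundamental groups up to isomorphism. If $n=3$, the orientable ones have finitely many diffeomorphism types.
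\end{ithm}

The common tool is established in Section \ref{sec-bishop}. Let $N(x,y)$ be the number of homotopy classes of paths from $x$ to $y$ which contain a timelike curve. Call a function $u$ \emph{steep} if $u(y)-u(x)\geq\tau(x,y)$ for $x\leq y$. Put $c_n:=\omega_n/((n+1)(n+2))$, where $\omega_n$ is the volume of the Euclidean unit $n$-ball.

\begin{ithm}{thm-bishop}{Bishop inequality in phase space}
Let $M^{n+1}$ be globally hyperbolic and satisfy \eqref{RK}. Let $u$ be steep on an open causally convex set $U$. Then, for all $\lambda>0$,
\[
\int_U\int_U N(x,y)\,\big(\lambda-u(y)+u(x)\big)_+\,\dd x\,\dd y\leq c_n\,e^{K\lambda^2/6}\,\lambda^{n+2}\,\vol(U).
\]
\end{ithm}

\begin{rem}
Counting geodesics by integrating the Jacobian of the exponential map goes back to Berger--Bott \cite{BB62}, see also \cite{Man97}, and averaging along the geodesic flow is central in \cite{Col97}. The Lorentzian ingredient is the weight $(\lambda-\dd u(v))_+$. It has finite integral over each future cone, and it is convex in $\dd u(v)$. Hence a bound on the increment of $u$ along a geodesic suffices, and no pointwise control of velocities is needed. Near a smooth limit, maximizing geodesics use up almost all of the available weight. This leaves no room for a second homotopy class.

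The resulting Theorem \ref{thm-loc} can be read as a local form of topological censorship \cite{FSW93}, with no asymptotic assumptions. Theorem \ref{thm-stab} then says that a four-dimensional spacetime obeying the strong energy condition cannot hide topology at small scales behind a smooth large-scale geometry. That five dimensions are more flexible is familiar from the solitons of supergravity \cite{GW14}.
\end{rem}

\section{Cauchy slabs and their convergence}\label{sec-conv}
A \emph{spacetime} is a smooth, connected, time-oriented Lorentzian manifold. Timelike vectors and curves are future directed, and Cauchy hypersurfaces are smooth and spacelike. We write $\tau\geq0$ for the time-separation, $I(p,q)$ and $J(p,q)$ for the chronological and causal diamonds, and $\diam^\tau(U):=\sup_{U\times U}\tau$. Integration $\dd x$ is with respect to $\vol$.

We use standard causality theory \cite{ONe83,BEE96}. In a globally hyperbolic spacetime, $\tau$ is finite and continuous, $\leq$ is closed, and points $x\ll y$ are joined by a maximizing geodesic. Covering spaces and connected, open, causally convex subsets are again globally hyperbolic. The flow of a complete timelike vector field identifies $M$ with $\R\times\Sigma$, for any Cauchy hypersurface $\Sigma$, and gives a deformation retraction $\rho\colon M\to\Sigma$.

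\begin{lem}[Connectedness]\label{lem-conn}
In a globally hyperbolic spacetime, every diamond $I(p,q)$ is connected. If $\Sigma$ is a Cauchy hypersurface and $p\in I^-(\Sigma)$, then $I^+(p)\cap\Sigma$ is connected.
\end{lem}
\begin{proof}
Let $Z$ be $I(p,q)$ or $I^+(p)\cap J^-(\Sigma)$. A timelike curve from $p$ to a point of $Z$ lies in $Z$, apart from $p$. It starts in the future cone of $p$ within a small normal neighborhood, and this cone is a connected subset of $Z$. So $Z$ is connected. Finally, $\rho$ maps $I^+(p)\cap J^-(\Sigma)$ onto $I^+(p)\cap\Sigma$.
\end{proof}

\begin{defi}[Convergence of Cauchy slabs]\label{def-conv}
A \emph{Cauchy slab} is a set $A=J^+(\Sigma^-)\cap J^-(\Sigma^+)$, where $\Sigma^\pm$ are compact Cauchy hypersurfaces and $\Sigma^+\subset I^+(\Sigma^-)$. It is compact and causally convex; its interior is denoted by $A^\circ$. Slabs $A_i\subset M_i$ \emph{converge} to $A\subset M$ if there are Borel maps $\phi_i\colon A_i\to A$ such that
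\begin{enumerate}
\item $\sup_{x,y\in A_i}|\tau_i(x,y)-\tau(\phi_i(x),\phi_i(y))|\to0$;
\item $(\phi_i)_\sharp(\vol|_{A_i})\to\vol|_A$ weakly.
\end{enumerate}
\end{defi}

By (ii), the sets $\phi_i(A_i)$ become dense in $A$. So every $z\in A$ is \emph{approximated} by points $z_i\in A_i$, meaning that $\phi_i(z_i)\to z$.

\begin{rem}[Relation to other notions]
Condition (i), together with this density, gives Gromov--Hausdorff convergence in the sense of \cite{Nol04,MS24}. In \cite[Def.\ 9.3]{MS25}, time-separations and measures are compared on the vertices of nets of diamonds. Suppose that such a convergence is realized by nets whose diamonds correspond to one another and shrink to points of $M$ under refinement. Send $x\in A_i$ into the diamond of $M$ which corresponds to the first diamond containing $x$. For $x\in J(p,q)$ and $y\in J(p',q')$ one has $\tau_i(q,p')\leq\tau_i(x,y)\leq\tau_i(p,q')$. So, refining the nets slowly, we obtain (i) and (ii). We make no claim about sequences which converge only through nets of long, thin diamonds. Note also that convergence of volume is part of our hypothesis, whereas in positive signature it follows from \cite{Col97}.
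\end{rem}

\begin{lem}[Convergence of diamonds]\label{lem-basic}
Let $A_i$ converge to $A$.
\begin{enumerate}
\item Let $x_i\leq y_i$ approximate $x$ and $y$, possibly along a subsequence. If one of $x,y$ lies in $A^\circ$, then $x\leq y$.
\item Let $p_i,q_i$ approximate points $p\ll q$ of $A^\circ$. If $C\subset I(p,q)$ is compact and $O$ is a neighborhood of $J(p,q)$, then
\[
\phi_i^{-1}(C)\subset I(p_i,q_i)\subset\phi_i^{-1}(O)\quad\text{for all large }i.
\]
In particular, $\liminf_i\vol(I(p_i,q_i))\geq\vol(I(p,q))$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Suppose that $x\in A^\circ$; the other case is symmetric. Let $z_i$ approximate a point $z\ll x$ of $A$. For large $i$ we have $z_i\ll x_i\leq y_i$, so $\tau_i(z_i,y_i)\geq\tau_i(z_i,x_i)$. In the limit $\tau(z,y)\geq\tau(z,x)>0$. Now let $z\to x$.

(ii) The first inclusion holds because $\tau(p,\cdot)$ and $\tau(\cdot,q)$ have a positive minimum on $C$. The second follows from (i) and the compactness of $A$. The volume bound follows from the first inclusion and weak convergence.
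\end{proof}

\section{A Bishop inequality in phase space}\label{sec-bishop}
In this section $M^{n+1}$ is globally hyperbolic and satisfies \eqref{RK}, the set $U\subset M$ is open and causally convex, and $\lambda>0$. For $Z\subset M$, let $T^+Z$ be the set of timelike vectors based in $Z$. The \emph{Liouville measure} on $TM$ is $\dd\mu=\dd z\,\dd v$, where $\dd v$ is the Lebesgue measure which $g$ induces on $T_zM$. It is invariant under the geodesic flow. We write $\gamma_v$ for the geodesic with $\gamma_v'(0)=v$.

\begin{defi}[Steep functions and their weight]
A Borel function $u\colon U\to\R$ is \emph{steep} if $u(y)-u(x)\geq\tau(x,y)$ for all $x\leq y$ in $U$. The \emph{weight} of a Borel set $B\subset T^+U$ is
\[
\W(B):=\int_B\big(\lambda-\dd u(v)\big)_+\,\dd\mu(v).
\]
\end{defi}

\begin{lem}[Total weight]\label{lem-weight}
A steep function is differentiable almost everywhere, so $\W$ is well defined. For Borel sets $Z\subset U$,
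\[
\W(T^+Z)\leq c_n\lambda^{n+2}\vol(Z),
\]
with equality if $g(\nabla u,\nabla u)=-1$ on $Z$.
\end{lem}
\begin{proof}
In a coordinate box whose coordinate vector fields are all future timelike, $u$ is non-decreasing in each variable. Such functions are differentiable almost everywhere \cite{CC87}. At a point of differentiability, steepness gives $\dd u(v)\geq|v|$ for all timelike $v$. Hence $\dd u(v)=\theta v^0$ in a suitable orthonormal frame, where $\theta=|\nabla u|\geq1$. The integral over the future cone is
\[
\int_0^\infty(\lambda-\theta s)_+\,\omega_ns^n\,\dd s=c_n\lambda^{n+2}\theta^{-(n+1)}.\qedhere
\]
\end{proof}

A timelike geodesic is \emph{homotopically maximizing} if it lifts to a maximizing geodesic in the universal cover $\tilde M$. Maximizing geodesics have this property. Since $\tilde M$ is globally hyperbolic, each of the $N(x,y)$ classes from $x$ to $y$ contains a homotopically maximizing geodesic. Here homotopies fix the endpoints but need not be causal. Thus, for any lift $\tilde x$ of $x$, the number $N(x,y)$ counts the lifts of $y$ in $I^+(\tilde x)$.

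\begin{prop}[Counting a family of geodesics]\label{prop-count}
Let $u$ be steep on $U$, and let $\G$ be a Borel set of homotopically maximizing timelike geodesics $\gamma\colon[\alpha,\beta]\to U$ of length at most $L$. Let $\alpha\leq a<b\leq\beta$, and let $B\subset T^+U$ be a Borel set containing $\gamma'(s)$ for all $\gamma\in\G$ and $s\in[a,b]$. Put
\[
h(\gamma):=\Big(\lambda-\frac{u(\gamma(b))-u(\gamma(a))}{b-a}\Big)_+ .
\]
Then
\[
\int_U\int_U\ \sum_{\gamma\in\G\text{ from }x\text{ to }y}h(\gamma)\,\dd x\,\dd y\leq(\beta-\alpha)^{n+1}e^{KL^2/6}\,\W(B).
\]
\end{prop}
\begin{proof}
Identify $\gamma$ with $v=\gamma'(\alpha)$. The endpoint map $v\mapsto(\gamma(\alpha),\gamma(\beta))$ is smooth. Its Jacobian with respect to $\mu$ and $\vol\otimes\vol$ is
\[
(\beta-\alpha)^{n+1}\,\big|\det\,(\dd\exp_{\gamma(\alpha)})_{(\beta-\alpha)v}\big|.
\]
A geodesic in $\G$ has no conjugate points before its endpoint. By the Raychaudhuri equation, the $n$-th root $y$ of the determinant of its normal Jacobi tensor satisfies $y''\leq\kappa^2y$ in arclength, where $\kappa^2=K/n$. So the determinant above is at most $(\sinh(\kappa L)/\kappa L)^n\leq e^{KL^2/6}$. By the area formula, it remains to show that $\int_\G h\,\dd\mu\leq\W(B)$.

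By Fubini's theorem and the invariance of $\mu$, for almost every $\gamma\in\G$ the function $u$ is differentiable at $\gamma(s)$ for almost every $s$. Since $u\circ\gamma$ is non-decreasing, we then have $\int_a^b\dd u(\gamma'(s))\,\dd s\leq u(\gamma(b))-u(\gamma(a))$. Jensen's inequality gives
\[
h(\gamma)\leq\frac1{b-a}\int_a^b\big(\lambda-\dd u(\gamma'(s))\big)_+\,\dd s .
\]
For each $s\in[a,b]$, the map $\gamma\mapsto\gamma'(s)$ is injective, preserves $\mu$, and sends $\G$ into $B$. Integrating over $\G$ proves the claim.
\end{proof}

\begin{thm}[Bishop inequality in phase space]\label{thm-bishop}
If $u$ is steep on $U$, then
\[
\int_U\int_U N(x,y)\,\big(\lambda-u(y)+u(x)\big)_+\,\dd x\,\dd y\leq c_n\,e^{K\lambda^2/6}\,\lambda^{n+2}\,\vol(U).
\]
\end{thm}
\begin{proof}
Let $\G$ consist of the homotopically maximizing timelike geodesics $[0,1]\to U$ along which $u$ increases by less than $\lambda$. By steepness their length is less than $\lambda$. Apply Proposition \ref{prop-count} with $[a,b]=[0,1]$ and $B=T^+U$, and then Lemma \ref{lem-weight}.
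\end{proof}

The constant $c_n$ is optimal. Indeed, for $U=(0,T)\times\T^n$ in the flat spacetime $\R\times\T^n$, with $u=t$ and $K=0$, the ratio of the two sides tends to $1$ as $T\to\infty$.

\section{Finiteness}\label{sec-fin}
As in \cite{And90}, the aim is to bound the size of a presentation of the fundamental group. We use Macbeath's theorem \cite[Thm.\ I.8.10]{BH99}. Let a group $\Gamma$ act by homeomorphisms on a simply connected space, and let $O$ be a path-connected open set whose translates cover the space. Then $\Gamma$ has a presentation with generating set $\{\sigma\in\Gamma:\sigma O\cap O\neq\emptyset\}$ and relators of length three.

\begin{thm}[Finiteness]\label{thm-fin}
Fix $n\geq1$, $K\geq0$ and $T,V_0,v_0>0$. Consider the globally hyperbolic spacetimes $M^{n+1}$ which satisfy \eqref{RK} and admit a compact Cauchy hypersurface $U_0$ and open causally convex sets $U_2\supset U_1\supset U_0$ with
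\begin{enumerate}
\item $\diam^\tau(U_2)\leq T$ and $\vol(U_2)\leq V_0$;
\item $\vol(I^\pm(x)\cap U_{j+1})\geq v_0$ for $x\in U_j$ and $j=0,1$.
\end{enumerate}
These spacetimes have finitely many fundamental groups up to isomorphism. If $n=3$, the orientable ones have finitely many diffeomorphism types.
\end{thm}
\begin{proof}
Write $\Sigma=U_0$ and $\Gamma=\pi_1(M)$. A tilde on a set denotes its preimage in $\tilde M$. Note that $\tilde\Sigma$ is a simply connected Cauchy hypersurface of $\tilde M$.

\step{1}{Volumes of cones in the universal cover.}
The function $u(x):=\sup_{z\in U_2}\tau(z,x)$ is steep on $U_2$ and takes values in $[0,T]$. Theorem \ref{thm-bishop} with $\lambda=2T$ gives
\[
\int_{U_2}\int_{U_2}N(x,y)\,\dd x\,\dd y\leq C_0:=2^{n+2}c_ne^{2KT^2/3}T^{n+1}V_0 .
\]
For $x\in U_2$, with lift $\tilde x$, put
\begin{align*}
F(x)&:=\int_{U_2}N(x,y)\,\dd y=\vol(I^+(\tilde x)\cap\tilde U_2),\\
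P(x)&:=\int_{U_2}N(y,x)\,\dd y=\vol(I^-(\tilde x)\cap\tilde U_2).
\end{align*}
Both functions have integral at most $C_0$ over $U_2$. Since $P$ is non-decreasing towards the future, (ii) implies
\begin{equation}\label{eq-P}
P\leq C_0/v_0\quad\text{on }U_1 .
\end{equation}
Let $m:=2C_0/v_0$. Call $a\in U_2$, and each of its lifts, \emph{good} if $F(a)\leq m$. The points of $U_2$ which are not good have volume at most $v_0/2$. So by (ii), for each $z\in\tilde U_1$,
\begin{equation}\label{eq-good}
\text{the set $G(z)$ of good points in $I^-(z)\cap\tilde U_2$ has volume at least }v_0/2 .
\end{equation}
Moreover $N(a,y)\geq N(a,x)$ whenever $x\ll y$. Using (ii) once more, we get
\begin{equation}\label{eq-N}
N(a,x)\leq m/v_0\quad\text{for all good }a\in U_2\text{ and all }x\in\Sigma .
\end{equation}

\step{2}{An invariant cover of $\tilde\Sigma$.}
Choose a maximal family $x_1,\dots,x_k\in\Sigma$ such that the sets $I^-(x_j)\cap U_1$ are pairwise disjoint. Then $k\leq V_0/v_0$. Let $\mathcal X$ be the set of all lifts of these points. For $\xi\in\mathcal X$ put
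\[
O(\xi):=\bigcup_{z\in I^-(\xi)\cap\tilde U_1}I^+(z)\cap\tilde\Sigma .
\]
Each set in this union contains $\xi$ and is connected by Lemma \ref{lem-conn}. So $O(\xi)$ is connected and open in $\tilde\Sigma$. By maximality, every $x\in\Sigma$ has a common predecessor in $U_1$ with some $x_j$. Lifting the two timelike curves shows that the sets $O(\xi)$ cover $\tilde\Sigma$.

\step{3}{Each $O(\xi)$ meets boundedly many others.}
Fix $\xi\in\mathcal X$. Let $\Theta$ be the set of triples $(a,y,a')$ with
\[
a\in G(\xi),\qquad y\in I^+(a)\cap\tilde U_1,\qquad a'\in G(y).
\]
By \eqref{eq-P} and the definition of good points, $\Theta$ has product measure at most $m(C_0/v_0)^2$.

For $\xi'\in\mathcal X$, let $\Theta(\xi')\subset\Theta$ be the subset where $a'\ll\xi'$. By \eqref{eq-N}, each triple belongs to at most $km/v_0$ of these subsets. Now suppose that $x\in O(\xi)\cap O(\xi')$. Then there are $z,z'\in I^-(x)\cap\tilde U_1$ with $z\ll\xi$ and $z'\ll\xi'$, and therefore
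\[
G(z)\times\big(I^+(x)\cap\tilde U_1\big)\times G(z')\subset\Theta(\xi').
\]
By \eqref{eq-good} and (ii), this set has measure at least $v_0^3/4$. Hence the number of $\xi'$ with $O(\xi)\cap O(\xi')\neq\emptyset$ is at most $d:=4km^2C_0^2/v_0^6$.

\step{4}{Conclusion.}
Since $\Sigma$ is connected, we can choose lifts $\xi_1,\dots,\xi_k$ of the points $x_j$, one at a time and in a suitable order, so that $O:=\bigcup_jO(\xi_j)$ is connected. The translates of $O$ cover $\tilde\Sigma$. As $\Gamma$ acts freely on $\mathcal X$, Step 3 shows that at most $kd$ elements $\sigma\in\Gamma$ satisfy $\sigma O\cap O\neq\emptyset$. By Macbeath's theorem, $\Gamma$ belongs to a finite list of groups depending only on $n,K,T,V_0,v_0$.

Finally, only finitely many closed orientable $3$-manifolds have a given fundamental group. This follows from geometrization: the group determines the prime summands, up to orientations and up to replacing lens spaces by lens spaces of the same order \cite[Sec.\ 2.1]{AFW15}. Since $M\cong\R\times\Sigma$, the last assertion follows.
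\end{proof}

Let $\tau_\Sigma$ be the signed time-separation from $\Sigma$. It equals $\sup_{y\in\Sigma}\tau(y,\cdot)$ on $J^+(\Sigma)$ and $-\sup_{y\in\Sigma}\tau(\cdot,y)$ on $J^-(\Sigma)$.

\begin{cor}[Finiteness under a mean curvature bound]\label{cor-fin}
The conclusions of Theorem \ref{thm-fin} hold for the class of globally hyperbolic spacetimes $M^{n+1}$ which satisfy \eqref{RK} and have a compact Cauchy hypersurface $\Sigma$, of volume at most $V_0$ and mean curvature $|H|\leq\Lambda$, such that
\[
\vol\{y\in I^\pm(x):|\tau_\Sigma(y)-\tau_\Sigma(x)|<1\}\geq v_0\quad\text{whenever }|\tau_\Sigma(x)|<1 .
\]
\end{cor}
\begin{proof}
The function $\tau_\Sigma$ is continuous and steep. Hence the sets $U_j:=\{|\tau_\Sigma|<j\}$, $j=1,2$, are open and causally convex, and $\diam^\tau(U_2)\leq4$. Volume comparison along the geodesics normal to $\Sigma$ \cite{TG13} gives $\vol(U_2)\leq C(n,K,\Lambda)V_0$.
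\end{proof}

\begin{rem}
If $(\Sigma,h)$ is a closed Riemannian manifold with $\Ric_h\geq-\frac{n-1}4h$, then $-\dd t^2+\cos^2(t/2)\,h$ on $(-\pi,\pi)\times\Sigma$ satisfies the strong energy condition. By the Bishop--Gromov inequality, an upper diameter bound and a lower volume bound for $h$ give the remaining hypotheses of Corollary \ref{cor-fin}. So, up to scaling, the corollary contains Anderson's theorem.
\end{rem}

\section{Loops in small diamonds}\label{sec-loc}
In this section and the next, $M_i$ and $M$ are globally hyperbolic spacetimes of dimension $n+1$, all $M_i$ satisfy \eqref{RK}, and the slabs $A_i\subset M_i$ converge to $A\subset M$ through maps $\phi_i$. We fix an auxiliary Riemannian distance on $M$.

\begin{thm}[Small loops are locally trivial]\label{thm-loc}
Let $o\in A^\circ$ and let $O$ be a neighborhood of $o$. Then there is a neighborhood $O'$ of $o$ with the following property. For all large $i$ there is a non-empty connected open set $V_i\subset M_i$ with
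\[
\phi_i^{-1}(O')\subset V_i\subset\phi_i^{-1}(O),
\]
such that every loop in $V_i$ is null-homotopic in $\phi_i^{-1}(O)$.
\end{thm}
\begin{proof}
\step{1}{Set-up.}
Let $c$ be a unit speed timelike geodesic with $c(0)=o$. Fix $r>0$ so small that $J(c(-r),c(r))$ lies in the interior of $O\cap A$ and in a convex normal neighborhood. Put $D:=I(c(-r),c(r))$ and $u:=\tau(c(-r),\cdot)$. Points $x\ll y$ of $D$ are joined by exactly one timelike geodesic, and it is maximizing. On $D$ the function $u$ is smooth, with $g(\nabla u,\nabla u)=-1$ and $u(c(s))=r+s$.

For each $s\in[-r,r]$, choose points $c_i(s)$ approximating $c(s)$. Put
\[
D_i:=I(c_i(-r),c_i(r)),\qquad u_i:=\tau_i(c_i(-r),\cdot).
\]
For large $i$ we have $D_i\subset\phi_i^{-1}(O)$. The function $u_i$ is steep on $D_i$, and $u_i-u\circ\phi_i\to0$ uniformly. We regard $D_i$ as a globally hyperbolic spacetime in its own right. The counting function $N_i$ and the term ``homotopically maximizing'' refer to homotopies in $D_i$.

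Let $\eps>0$ be small, and put
\[
\lambda:=6\eps,\qquad\Omega:=I(c(-3\eps),c(3\eps)),\qquad\Omega_i:=\phi_i^{-1}(\Omega).
\]
Then $\Omega_i\subset D_i$ for large $i$, and $\vol(\Omega_i)\to\vol(\Omega)$ because $\partial\Omega$ has measure zero. There is a constant $C_1$, independent of $\eps$, such that
\begin{equation}\label{eq-vols}
\vol(\Omega)\leq C_1\eps^{n+1},\qquad\vol\big(I(c(s),c(s+\eps))\big)\geq\eps^{n+1}/C_1\quad\text{for }s=-2\eps,\ \eps .
\end{equation}
Let $\W_i$ be the weight defined by $u_i$ and $\lambda$. Let $\M_i$ be the set of $v\in T^+D_i$ such that $\gamma_v\colon[-2,2]\to D_i$ is defined and maximizing. Below, $\eta(\eps)$ denotes quantities which do not depend on $i$ and tend to zero with $\eps$.

\step{2}{Maximizing geodesics carry almost all the weight.}
We claim that
\begin{equation}\label{eq-claim}
\limsup_{i\to\infty}\W_i(T^+\Omega_i\setminus\M_i)\leq\eta(\eps)\,\eps^{2n+3}.
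\end{equation}
In the limit spacetime, consider the open set $Q:=\{v\in T^+\Omega:\dd u(v)<\lambda\}$. It shrinks to the zero vector at $o$ as $\eps\to0$. So, for small $\eps$, the map
\[
E(v):=(\gamma_v(-3),\gamma_v(3))
\]
is a diffeomorphism of $Q$ onto an open set of chronologically related pairs in $D\times D$, with Jacobian at least $6^{n+1}(1-\eta(\eps))$.

Let $Q'$ be open with compact closure in $Q$. Let $\delta\in(0,1)$ be so small that $\gamma_v([-\delta,\delta])\subset\Omega$ for all $v\in\overline{Q'}$. For large $i$, every pair $(x,y)$ with $(\phi_i(x),\phi_i(y))\in E(Q')$ is chronologically related and lies in $D_i\times D_i$. Let $\G_i$ be the set of all maximizing geodesics $\gamma\colon[-3,3]\to D_i$ joining such pairs. For $\gamma\in\G_i$, define $v(\gamma)\in Q'$ by $E(v(\gamma))=(\phi_i\gamma(-3),\phi_i\gamma(3))$. Then
\begin{equation}\label{eq-close}
\sup_{\gamma\in\G_i,\ |s|\leq1}\operatorname{dist}\big(\phi_i\gamma(s),\gamma_{v(\gamma)}(s)\big)\longrightarrow0 .
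\end{equation}
Indeed, suppose that $v(\gamma_i)\to v$, $s_i\to s$ and $\phi_i\gamma_i(s_i)\to z$ along a subsequence. Convergence of the time-separations gives
\[
\tau(\gamma_v(-3),z)=(3+s)|v|,\qquad\tau(z,\gamma_v(3))=(3-s)|v| .
\]
Uniqueness of maximizers in $D$ then forces $z=\gamma_v(s)$, which proves \eqref{eq-close}.

By \eqref{eq-close}, for large $i$ we have $\gamma'(s)\in T^+\Omega_i\cap\M_i$ for all $\gamma\in\G_i$ and $|s|\leq\delta$. Since $|v|\leq\dd u(v)<\lambda$ on $Q$, these geodesics have length at most $7\lambda$. Apply Proposition \ref{prop-count} with $[a,b]=[-\delta,\delta]$. Again by \eqref{eq-close}, $h(\gamma)-h_\delta(v(\gamma))\to0$ uniformly, where
\[
h_\delta(v):=\Big(\lambda-\frac{u(\gamma_v(\delta))-u(\gamma_v(-\delta))}{2\delta}\Big)_+ .
\]
The function $h_\delta\circ E^{-1}$ on $E(Q')$, extended by zero, is lower semi-continuous. So weak convergence of the product measures yields
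\[
6^{n+1}e^{49K\lambda^2/6}\liminf_i\W_i(T^+\Omega_i\cap\M_i)\geq\iint_{E(Q')}h_\delta\circ E^{-1}\geq6^{n+1}(1-\eta(\eps))\int_{Q'}h_\delta\,\dd\mu .
\]
Let $\delta\to0$, and then let $Q'$ exhaust $Q$. By the equality case of Lemma \ref{lem-weight},
\[
\liminf_i\W_i(T^+\Omega_i\cap\M_i)\geq(1-\eta(\eps))\,c_n\lambda^{n+2}\vol(\Omega).
\]
On the other hand, the same lemma gives $\W_i(T^+\Omega_i)\leq c_n\lambda^{n+2}\vol(\Omega_i)$. Subtracting and using \eqref{eq-vols}, we obtain \eqref{eq-claim}.

\step{3}{There is no second homotopy class.}
Put $p_i:=c_i(-\eps)$ and $q_i:=c_i(\eps)$. We show that, if $\eps$ is small enough, then $N_i(p_i,q_i)=1$ for all large $i$. Suppose that $N_i(p_i,q_i)\geq2$ for infinitely many $i$, and restrict to these. Then $N_i\geq2$ on $X_i\times Y_i$, where
\[
X_i:=I(c_i(-2\eps),p_i),\qquad Y_i:=I(q_i,c_i(2\eps)).
\]
So each pair in $X_i\times Y_i$ is joined by two distinct homotopically maximizing geodesics $[0,1]\to D_i$. At most one of them extends to a maximizing geodesic $[-1,2]\to D_i$. Otherwise, following the first and then the extension of the second would give a maximizing curve with a corner.

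Let $\G_i'$ be the set of homotopically maximizing geodesics $[0,1]\to D_i$ from $X_i$ to $Y_i$ which have no such extension. No tangent vector of such a geodesic belongs to $\M_i$. For large $i$, these geodesics lie in $\Omega_i$ by Lemma \ref{lem-basic}, and $u_i$ increases by at most $5\eps=\lambda-\eps$ along them. Proposition \ref{prop-count}, with $[a,b]=[0,1]$, gives
\[
\eps\,\vol(X_i)\,\vol(Y_i)\leq e^{K\lambda^2/6}\,\W_i(T^+\Omega_i\setminus\M_i).
\]
By Lemma \ref{lem-basic}, \eqref{eq-vols} and \eqref{eq-claim}, this implies $C_1^{-2}\leq\eta(\eps)$. That is false for small $\eps$.

\step{4}{Conclusion.}
Fix such an $\eps$, and put $V_i:=I(p_i,q_i)$ and $O':=I(c(-\eps/2),c(\eps/2))$. Lemmas \ref{lem-conn} and \ref{lem-basic} give connectedness and the required inclusions. Let $\tilde p$ be a lift of $p_i$ to the universal cover of $D_i$. By Step 3, exactly one lift $\tilde q$ of $q_i$ lies in $I^+(\tilde p)$.

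Every point of $V_i$ lies on a timelike curve from $p_i$ to $q_i$, so $I(\tilde p,\tilde q)$ projects onto $V_i$. This projection is also injective. Indeed, if $z$ and $\sigma z$ lie in $I(\tilde p,\tilde q)$ for a deck transformation $\sigma$, then $\tilde p\ll\sigma z\ll\sigma\tilde q$, so $\sigma\tilde q=\tilde q$ and $\sigma$ is the identity. Hence the inclusion $V_i\subset D_i$ lifts to the universal cover. Every loop in $V_i$ is therefore null-homotopic in $D_i\subset\phi_i^{-1}(O)$.
\end{proof}

\section{Topological stability}\label{sec-stab}
Let $\Sigma_i$ and $\Sigma$ be the past boundaries of $A_i$ and $A$. We endow $\Sigma$ with its Riemannian distance $\mathsf d$, and write $B(\sigma,r)$ for open balls. We first turn Theorem \ref{thm-loc} into a statement about maps $\Sigma_i\to\Sigma$. The remaining arguments are topological. They are approximate versions of arguments from the theory of $UV^k$ and cell-like maps \cite{Lac77}.

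\begin{defi}[Property $(\mathrm P_k)$]
A sequence of continuous maps $f_i\colon\Sigma_i\to\Sigma$ has \emph{property $(\mathrm P_k)$} if for every $\eps>0$ there is $\delta\in(0,\eps]$ such that the following holds for all large $i$, uniformly in $\sigma\in\Sigma$. The set $f_i^{-1}(B(\sigma,\eps))$ is non-empty and, for $0\leq j\leq k$, every map from the $j$-sphere into $f_i^{-1}(B(\sigma,\delta))$ extends to a map from the $(j+1)$-disc into $f_i^{-1}(B(\sigma,\eps))$.
\end{defi}

\begin{prop}[Comparison maps]\label{prop-maps}
There are continuous maps $f_i\colon\Sigma_i\to\Sigma$ with property $(\mathrm P_1)$.
\end{prop}
\begin{proof}
\step{1}{Middle slices.}
On $A$ define the continuous function
\[
t(x):=\max_{z\in A}\tau(z,x)-\max_{z\in A}\tau(x,z).
\]
It is negative on $\Sigma^-$ and positive on $\Sigma^+$. It increases strictly along causal curves in $A^\circ$, by the reverse triangle inequality and because a timelike geodesic followed by a null one is not maximizing. So $S:=\{t=0\}$ is a compact acausal subset of $A^\circ$, which every inextendible timelike curve meets exactly once. In particular, $\rho|_S\colon S\to\Sigma$ is a homeomorphism.

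Define $t_i$ and $S_i\subset A_i$ in the same way. We identify $S_i$ with $\Sigma_i$ along a timelike flow, and let $\rho_i\colon M_i\to S_i$ be the retraction along this flow. Since $t_i-t\circ\phi_i\to0$ uniformly, $\phi_i(S_i)$ eventually lies in any given neighborhood of $S$.

\step{2}{Continuous approximation.}
Given $\eps>0$, cover $S$ by finitely many diamonds $I(p,q)$, with $p,q\in A^\circ$, such that $\rho(J(p,q))$ has diameter less than $\eps$. By Lemma \ref{lem-basic}, for large $i$ the corresponding open sets $I(p_i,q_i)$ cover $S_i$, and $\rho\circ\phi_i$ oscillates by less than $2\eps$ on each of them. Embed $\Sigma$ in a Euclidean space. A partition of unity, followed by the nearest point projection, gives continuous maps $f_i\colon S_i\to\Sigma$ with
\[
\sup_{S_i}\mathsf d(f_i,\rho\circ\phi_i)\to0 .
\]

\step{3}{Property $(\mathrm P_1)$.}
Fix $\sigma\in\Sigma$, and let $o\in S$ satisfy $\rho(o)=\sigma$. Along any subsequence the following hold.
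\begin{itemize}
\item[(a)] If $x_i\in S_i$ and $f_i(x_i)\to\sigma$, then $\phi_i(x_i)\to o$.
\item[(b)] If $z_i\in A_i$ and $\phi_i(z_i)\to o$, then $f_i(\rho_i(z_i))\to\sigma$.
\end{itemize}
Assertion (a) follows from Steps 1 and 2. For (b), note that $\rho_i(z_i)$ is causally related to $z_i$. By Lemma \ref{lem-basic}, each limit point of $\phi_i(\rho_i(z_i))$ is a point of $S$ causally related to $o$, and so it equals $o$.

Let $\eps>0$. By (b), there is a neighborhood $O$ of $o$ such that $\rho_i$ maps $\phi_i^{-1}(O)$ into $f_i^{-1}(B(\sigma,\eps))$ for large $i$. Take $O'$ and $V_i$ from Theorem \ref{thm-loc}. By (a), there is $\delta>0$ with $f_i^{-1}(B(\sigma,\delta))\subset V_i$ for large $i$. Applying $\rho_i$ to points and paths in $V_i$, and to null-homotopies in $\phi_i^{-1}(O)$, gives the required conditions at $\sigma$. Uniformity in $\sigma$ follows from the compactness of $\Sigma$.
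\end{proof}

\begin{lem}[Approximate lifting]\label{lem-lift}
Let $(f_i)$ have property $(\mathrm P_k)$ and let $\eps>0$. Then the following holds for all large $i$. Let $(P,P')$ be a pair of finite polyhedra with $\dim P\leq k+1$, and let $h\colon P\to\Sigma$ and $h'\colon P'\to\Sigma_i$ be maps with $f_i\circ h'=h|_{P'}$. Then $h'$ extends to a map $\tilde h\colon P\to\Sigma_i$ with $\mathsf d(f_i\circ\tilde h,h)<\eps$.
\end{lem}
\begin{proof}
Choose $\eps=\eps_{k+1}>\dots>\eps_0>0$ such that $(\mathrm P_k)$ holds with $(2\eps_{j-1},\eps_j/2)$ in the role of $(\delta,\eps)$. Subdivide $P$ so that the $h$-image of each simplex has diameter less than $\eps_0$. Define $\tilde h$ on the vertices outside $P'$ with error less than $\eps_0$.

Suppose that $\tilde h$ is defined on the $(j-1)$-skeleton with error less than $\eps_{j-1}$. Let $\sigma$ be the $h$-image of a vertex of a $j$-simplex not contained in $P'$. The boundary of this simplex is mapped into $f_i^{-1}(B(\sigma,2\eps_{j-1}))$. So $\tilde h$ extends over the simplex with values in $f_i^{-1}(B(\sigma,\eps_j/2))$, and the error is less than $\eps_j$.
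\end{proof}

The dimension enters only through the next lemma.

\begin{lem}[Three-dimensional slices]\label{lem-three}
If $n=3$, then $(\mathrm P_1)$ implies $(\mathrm P_3)$.
\end{lem}
\begin{proof}
Write $Z_r:=f_i^{-1}(B(\sigma,r))$. Let $\eps>0$ be less than a quarter of the injectivity radius of $\Sigma$. Let $\delta_1$ be given by $(\mathrm P_1)$, and put $\delta:=\delta_1/4$. Throughout, $i$ is large, independently of $\sigma$.

\step{1}{The map $H_2(Z_\delta;\mathbb Z)\to H_2(Z_{\delta_1};\mathbb Z)$ vanishes.}
Loops in $Z_{\delta_1}$ are null-homotopic in $\Sigma_i$, so $Z_{\delta_1}$ is orientable. Hence $H_2(Z_\delta;\mathbb Z)$ is generated by embedded, closed, connected, orientable surfaces. Let $F$ be such a surface, and let $Z$ be the component of $Z_{\delta_1}$ containing it. A null-homotopic loop cannot meet $F$ transversally exactly once. So $F$ separates $Z$ into two components.

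The sphere $\partial B(\sigma,\delta_1/2)$ is connected. By Lemma \ref{lem-lift}, any two points of its preimage under $f_i$ are joined by a path in $Z_{\delta_1}\setminus Z_\delta$, and such a path misses $F$. Therefore one component $Z'$ of $Z\setminus F$ is disjoint from this preimage. As $Z'$ is connected and accumulates on $F$, it lies in $Z_{\delta_1/2}$. Thus $Z'\cup F$ is a compact orientable manifold in $Z_{\delta_1}$ with boundary $F$.

\step{2}{Property $(\mathrm P_2)$.}
By Step 1, a map $\alpha\colon S^2\to Z_\delta$ is null-homologous in a component $Z$ of $Z_{\delta_1}$. By the choice of $\delta_1$, the inclusion of $Z$ lifts to the universal cover of the component of $Z_\eps$ containing $Z$. The lift of $\alpha$ is null-homologous in this simply connected space, hence null-homotopic by the Hurewicz theorem. So $\alpha$ is null-homotopic in $Z_\eps$.

\step{3}{Property $(\mathrm P_3)$.}
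The sets $f_i(\Sigma_i)$ become dense in $\Sigma$, so $Z_\delta\neq\Sigma_i$. The image of a map $\alpha\colon S^3\to Z_\delta$ therefore lies in a compact connected $3$-manifold in $Z_\delta$ with non-empty boundary. This manifold deformation retracts onto a $2$-complex $L$. Since $B(\sigma,\delta)$ is contractible, $f_i|_L$ extends over the cone on $L$ with values in this ball. By Step 2 and Lemma \ref{lem-lift} with $k=2$, the inclusion of $L$ is null-homotopic in $Z_{2\delta}$. Hence so is $\alpha$.
\end{proof}

A map $f\colon\Sigma'\to\Sigma$ is an \emph{$\eps$-equivalence} if there are a map $f'\colon\Sigma\to\Sigma'$ and homotopies $f\circ f'\simeq\mathrm{id}$ and $f'\circ f\simeq\mathrm{id}$, such that the tracks of the first, and the $f$-images of the tracks of the second, have diameter less than $\eps$. We use the three-dimensional version, due to Jakobsche \cite{Jak88}, of the $\alpha$-approximation theorem of Chapman and Ferry. Jakobsche assumes that there are no fake $3$-cells, which holds by Perelman's proof of the Poincar\'e conjecture \cite{MT07}.

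\begin{thm}[Jakobsche]\label{thm-jak}
For every closed Riemannian $3$-manifold $\Sigma$ there is $\eps>0$ such that every closed $3$-manifold admitting an $\eps$-equivalence to $\Sigma$ is homeomorphic to $\Sigma$.
\end{thm}

\begin{thm}[Topological stability]\label{thm-stab}
Let $M_i$ and $M$ be globally hyperbolic spacetimes of dimension $n+1$. Assume that all $M_i$ satisfy \eqref{RK}, and that Cauchy slabs $A_i\subset M_i$ converge to a Cauchy slab $A\subset M$. Then, for all large $i$:
\begin{enumerate}
\item $\pi_1(M_i)\cong\pi_1(M)$;
\item if $n\leq3$, then $\Sigma_i$ is diffeomorphic to $\Sigma$, and $M_i$ to $M$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $f_i$ be given by Proposition \ref{prop-maps}, and let $\eps$ be less than the injectivity radius of $\Sigma$.

(i) Apply Lemma \ref{lem-lift} with $k=1$. Lifting based loops shows that $f_i$ is surjective on fundamental groups, since $\eps$-close loops in $\Sigma$ are homotopic. Lifting discs relative to their boundary shows that it is injective.

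(ii) For $n\leq2$ this follows from (i) and the classification of closed curves and surfaces. Let $n=3$. By Lemma \ref{lem-three}, we may use Lemma \ref{lem-lift} with $k=3$. First lift the identity of $\Sigma$, to obtain $f_i'\colon\Sigma\to\Sigma_i$ with $\mathsf d(f_i\circ f_i',\mathrm{id})<\eps$. Minimizing geodesics give a homotopy from $\mathrm{id}$ to $f_i\circ f_i'$. Precomposing it with $f_i$ gives a homotopy $h\colon\Sigma_i\times[0,1]\to\Sigma$ from $f_i$ to $f_i\circ f_i'\circ f_i$.

Now lift $h$, with the prescribed values $\mathrm{id}$ and $f_i'\circ f_i$ at the two ends. The $f_i$-images of the tracks of the lift have diameter less than $3\eps$. So $f_i$ is a $3\eps$-equivalence for large $i$. Since $\eps$ is arbitrary, Theorem \ref{thm-jak} shows that $\Sigma_i$ is homeomorphic to $\Sigma$ for large $i$. By Moise's theorem, homeomorphic smooth $3$-manifolds are diffeomorphic.
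\end{proof}

\section{Failure of stability in higher dimensions}\label{sec-ex}
We insert small copies of $\CP^2$ into a flat $4$-torus. This creates negative spatial Ricci curvature, which we compensate by a non-constant lapse. The form of the metric is borrowed from the Majumdar--Papapetrou and Kastor--Traschen solutions \cite{KT93}.

\begin{lem}[Curvature of the ansatz]\label{lem-ansatz}
Let $(X,k)$ be a Riemannian $4$-manifold with Laplacian $\Delta$, let $w\in C^\infty(X)$ and $\eps>0$. On the region where $\psi:=w-\eps t^2$ is positive, consider
\[
g=-\psi^{-2}\dd t^2+\psi\,k .
\]
Then $g$ satisfies the strong energy condition wherever
\begin{equation}\label{eq-two}
\frac{\Delta w}{\psi^2}\leq4\eps\psi-4\eps^2t^2\qquad\text{and}\qquad\Ric_k\geq\Big(\frac32\frac{\Delta w}\psi-3\eps\psi^2\Big)k .
\end{equation}
\end{lem}
\begin{proof}
The slices have metric $h=\psi k$, lapse $\nu=\psi^{-1}$ and unit normal $e_0=\psi\,\partial_t$. Their second fundamental form is $\kappa h$, with $\kappa=-\eps t$ constant on each slice. The Gauss--Codazzi and evolution equations give $\Ric(e_0,e)=0$ for $e\in TX$, and
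\begin{align*}
\Ric(e_0,e_0)&=\nu^{-1}\Delta_h\nu-4e_0(\kappa)-4\kappa^2,\\
\Ric|_{TX}&=\Ric_h-\nu^{-1}\mathrm{Hess}_h\,\nu+\big(e_0(\kappa)+4\kappa^2\big)h .
\end{align*}
Here $e_0(\kappa)=-\eps\psi$. Put $f:=-\log\psi$ on a slice, so that $\Delta f=|\dd f|_k^2-\Delta w/\psi$. The formulas for a conformal change give
\[
\nu^{-1}\Delta_h\nu=\psi^{-1}\Delta f,\qquad\Ric_h-\nu^{-1}\mathrm{Hess}_h\,\nu=\Ric_k-\tfrac32\,\dd f\otimes\dd f+\tfrac12(\Delta f)\,k .
\]
Hence, if $\hat e$ is a $k$-unit vector and $e=\psi^{-1/2}\hat e$,
\begin{align*}
\Ric(e_0,e_0)&\geq-\psi^{-2}\Delta w+4\eps\psi-4\eps^2t^2,\\
\Ric(e_0,e_0)+\Ric(e,e)&\geq\psi^{-1}\big(\Ric_k(\hat e,\hat e)-\tfrac32\Delta w/\psi\big)+3\eps\psi .
\end{align*}
Both right-hand sides are non-negative under \eqref{eq-two}. Every unit timelike vector has the form $v=\cosh\beta\,e_0+\sinh\beta\,e$, and then
\[
\Ric(v,v)=\Ric(e_0,e_0)+\sinh^2\beta\,\big(\Ric(e_0,e_0)+\Ric(e,e)\big)\geq0 .\qedhere
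\]
\end{proof}

We need two results of Perelman \cite{Per97}; see also \cite[Secs.\ 1 and 3]{Rei23}. First, the complement of an open disc in $\CP^2$ carries a metric of positive Ricci curvature whose boundary is a strictly convex round unit sphere. Second, suppose that two manifolds of positive Ricci curvature have isometric compact boundary components, whose second fundamental forms have positive definite sum. Then they can be glued to a smooth manifold of positive Ricci curvature, changing the metrics only near the seam \cite[Thm.\ 2]{BWW19}.

\begin{lem}[The model]\label{lem-model}
On $Y=\CP^2\setminus\{\mathrm{point}\}$ there are a complete metric $k_0$ and a bounded smooth function $w_0\geq1$ with
\begin{equation}\label{eq-model}
\Delta w_0\leq0,\qquad\Ric_{k_0}\geq\frac32\,\frac{\Delta w_0}{w_0}\,k_0 .
\end{equation}
Moreover, outside a compact set, $k_0$ is the Euclidean metric on a region $\{\varrho>R/2\}\subset\R^4$, where $\varrho$ is the radial coordinate, and there $w_0=1+m\varrho^{-2}$ with $m\geq0$.
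\end{lem}
\begin{proof}
Attach to Perelman's manifold an end $\dd r^2+a(r)^2g_{S^3}$. Choose $a$ increasing and concave, with initial value $1$ and small initial slope, strictly concave at first and eventually linear. The gluing theorem gives a metric with $\Ric\geq0$ on $Y$. After shifting $r$, we have $a=\delta r$ for $r\geq r_1>0$, with $\delta\in(0,1)$.

Now modify $a$ on $[r_1+1,\infty)$, so that it is convex on $[r_1,\infty)$ and $a'=1$ for large $r$. This defines $k_0$. For $r\geq r_1$ put
\[
w_0:=\frac{2}{a^2}\Big(\frac{\delta r_1^2}2+\int_{r_1}^ra(s)\,\dd s\Big).
\]
This equals $1/\delta$ on $[r_1,r_1+1]$, and we extend it by that constant to the rest of $Y$. Clearly \eqref{eq-model} holds on the part where $r\leq r_1+1$, including Perelman's manifold.

For $r\geq r_1$ we have $aw_0'+2a'w_0=2$. Differentiating gives
\[
\Delta w_0=w_0''+3\frac{a'}aw_0'=-2\frac{a''}aw_0\leq0 .
\]
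The Ricci eigenvalues of $k_0$ there are $-3a''/a$ and $-a''/a+2(1-a'^2)/a^2$. As $a''\geq0$ and $0<a'\leq1$, both are at least $-3a''/a=\frac32\Delta w_0/w_0$. Where $a'=1$, the metric is Euclidean with $\varrho=a$, and $(a^2w_0)'=(a^2)'$ gives $w_0=1+m\varrho^{-2}$. Finally, $(a^3w_0')'\leq0$ shows that $w_0$ is non-increasing. So $1\leq w_0\leq1/\delta$ and $m\geq0$.
\end{proof}

\begin{thm}[Failure in higher dimensions]\label{thm-ex}
For every $n\geq4$ there are globally hyperbolic spacetimes $M_i^{n+1}$, satisfying the strong energy condition and with Cauchy hypersurfaces $(\T^4\,\#\,i\,\CP^2)\times\T^{n-4}$, which contain Cauchy slabs converging to the slab $[0,1]\times\T^n$ of the flat spacetime $\R\times\T^n$. In particular, $b_2(M_i)\to\infty$.
\end{thm}
\begin{proof}
\step{1}{The construction for $n=4$.}
Fix $i$ distinct points in a flat torus $\T^4$. Near each of them, let $\varrho$ be the distance from it. Let $G\geq0$ be smooth away from these points and equal to $\varrho^{-2}$ near each of them. Then $\Delta G$ is bounded. In Steps 1 and 2, constants $C,C'$ may depend on $i$, but not on $\eps$.

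For small $\eps>0$, replace each ball $\{\varrho<\eps R\}$ by a copy of $Y\setminus\{\varrho\geq R\}$ with the metric $\eps^2k_0$. This gives a smooth metric $k_\eps$ on $X=\T^4\,\#\,i\,\CP^2$. Let $w_\eps$ equal $w_0$ on the inserted pieces and $1+m\eps^2G$ elsewhere. By Lemma \ref{lem-model}, $w_\eps$ is smooth and $1\leq w_\eps\leq C$. On $(-2,2)\times X$ consider
\[
g_\eps:=-\psi^{-2}\dd t^2+\psi\,k_\eps,\qquad\psi:=w_\eps-\eps t^2 .
\]
For small $\eps$ we have $\frac12\leq\psi\leq C$, so the slices are Cauchy hypersurfaces.

We check \eqref{eq-two}. On the inserted pieces it follows from \eqref{eq-model}, which is scale invariant, together with $\psi\leq w_\eps$ and $\Delta w_\eps\leq0$. Elsewhere $k_\eps$ is flat and $\Delta w_\eps\leq C\eps^2$, so \eqref{eq-two} holds for small $\eps$. Thus $g_\eps$ satisfies the strong energy condition.

\step{2}{Convergence as $\eps\to0$.}
Let $\pi\colon X\to\T^4$ send each inserted piece to the center of the ball it replaces, and let $\pi$ be the identity elsewhere. Put $\phi_\eps(t,x):=(t,\pi(x))$ on $[0,1]\times X$. The volume element of $g_\eps$ is $\psi\,\dd t\,\dd\vol_{k_\eps}$. The function $\psi$ is bounded, and it tends to $1$ uniformly outside any fixed neighborhood of the chosen points. So the volume measures converge.

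Consider points $(t,x)$ and $(t+s,y)$ of the slab with $s\geq0$. Let $d$ be the distance of $\pi(x)$ and $\pi(y)$ in $\T^4$, and let $\tau_\eps$ be the time-separation of the two points. The removed balls and the inserted pieces have intrinsic diameter at most $C\eps$. So the $k_\eps$-distance $d_\eps$ of $x$ and $y$ satisfies $|d_\eps-d|\leq C\eps$. Since $\psi\geq1-\eps$ on the slab, comparison with a product metric gives
\[
\tau_\eps^2\leq\big((1-\eps)^{-2}s^2-(1-\eps)d_\eps^2\big)_+ .
\]

For the opposite bound, fix a small $r>0$. Let $Z\subset X$ be the preimage of the $r$-balls about the chosen points. For small $\eps$, each component of $Z$ has intrinsic diameter at most $Cr$. So $x$ and $y$ are joined by a path of length at most $d$ outside $Z$ and at most $Cr$ inside $Z$. As $\psi$ is bounded, the part inside $Z$ can be traversed by a timelike curve in total coordinate time $C'r$. Traversing the remainder at constant speed, we get
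\[
\tau_\eps^2\geq(s-C'r)_+^2-d^2-o(1)\quad\text{as }\eps\to0,
\]
uniformly in the two points. Since $r$ is arbitrary, $\tau_\eps-(s^2-d^2)_+^{1/2}\to0$ uniformly. This is condition (i) of Definition \ref{def-conv}. Choosing $\eps=\eps_i$ small enough for each $i$ proves the theorem for $n=4$.

\step{3}{The case $n>4$.}
Take the metric product with a flat torus $\T^{n-4}$. The projection of a timelike vector to the first factor is timelike, so the strong energy condition persists. The time-separation of the product is $(\tau_\eps^2-d_{\T^{n-4}}^2)_+^{1/2}$, so the convergence persists as well.
\end{proof}

\begin{rem}
By Lemma \ref{lem-basic} and compactness, for large $i$ these spacetimes satisfy the hypotheses of Theorem \ref{thm-fin} with uniform constants. One can take for $U_0$, $U_1$ and $U_2$ the sets where $t=\frac12$, $\frac14<t<\frac34$ and $0<t<1$. So finiteness of diffeomorphism types also fails for $n\geq4$, as it does in Riemannian geometry \cite{Per97}. The examples contain matter, and we do not know whether stability holds for vacuum spacetimes of dimension at least five.
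\end{rem}

\end{document}
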